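\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}\newcommand{\M}{\mathcal M}
\newcommand{\pr}{\operatorname{pr}}\newcommand{\ev}{\operatorname{ev}}
\newcommand{\fr}{\operatorname{ind}_{\rm FR}}\newcommand{\eh}{\operatorname{ind}_{\rm EH}}
\newcommand{\Ho}{\operatorname{H}}\newcommand{\SH}{\operatorname{SH}}\newcommand{\HF}{\operatorname{HF}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmBa}{Theorem B.1}
\newtheorem*{thmBb}{Theorem B.2}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\title[Symplectic homology and higher capacities of star-shaped domains]{Positive ($S^1$-equivariant) symplectic homology of star-shaped domains and the Ekeland--Hofer capacities}
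\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the filtered positive ($S^1$-equivariant) symplectic homology of any star-shaped domain in $\R^{2n}$, with any coefficients, is the stable singular homology of the sublevel sets of a Rayleigh quotient. In the convex case these sets are equivalent to the sublevel sets of Clarke's dual functional, so this removes convexity, smoothness and non-degeneracy from a theorem of Matijevi\'c. The resulting min--max formula settles the conjecture that the Gutt--Hutchings and Ekeland--Hofer capacities agree. We prove $c_k^{EH}=c_k^{GH}$ for every star-shaped domain and every $k\ge2$. For $k=1$ we prove $c_1^{EH}\le c_1^{GH}$, and we give a smooth toric domain in $\R^6$ for which the inequality is strict.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

By a star-shaped domain in $\R^{2n}=\C^n$ we mean a set $W=\{H_W\le1\}$, where $H_W$ is continuous, positively $2$-homogeneous and positive away from the origin. It is \emph{nice} if $H_W$ is smooth away from the origin. In that case $\sigma(\partial W)$ denotes the set of periods of closed Reeb orbits, which is closed and nowhere dense.

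Let $\T=\R/\Z$ and $E=H^{1/2}(\T,\C^n)$, with the circle acting by time shift. For $x=\sum\hat x(k)e^{2\pi ikt}$, the norm and the action are
\[
\|x\|^2=|\hat x(0)|^2+2\pi\sum|k||\hat x(k)|^2,\qquad
\A(x)=\pi\sum k|\hat x(k)|^2=\tfrac12\big(\|x^+\|^2-\|x^-\|^2\big),
\]
where $E=E^-\oplus E^0\oplus E^+$ is the splitting by the sign of the frequency $k$. We write $S(\cdot)$ for unit spheres and $D=-i\partial_t$.

If $W=C$ is convex, Clarke's dual functional is $\Psi_C(y)=\int H_C^*(Dy)\,dt$, defined on the $H^1$ loops with mean zero and action one. Here $H_C^*$ is the Fenchel conjugate. Ekeland and Hofer \cite{EH87} defined $s_k(C)$ as the first level at which the sublevel sets of $\Psi_C$ have Fadell--Rabinowitz index at least $k$. Matijevi\'c \cite{Mat24} proved that $s_k(C)$ is the $k$-th Gutt--Hutchings capacity. Since $\Psi_C$ sees only the convex hull of a domain, a different functional is needed in general.

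\medskip\noindent\textbf{Spectral invariants}

For $m\ge0$, let $F_m\subset E$ be the closed span of the frequencies $k\le-m$, and let $U_m$ be the span of the frequencies $-m<k\le0$. Put $E_m=U_m\oplus E^+$ and $\dot U_m=U_m\setminus\{0\}$. Thus $E=E_m\oplus F_m$ and $\dim U_m=2nm$. We define
\[
\Psi^m_W(v)=\sup_{w\in F_m}\frac{\A(v+w)}{\int H_W(v+w)\,dt}\quad(v\in E_m\setminus\{0\}),\qquad X^m_L=\{\Psi_W^m<L\}.
\]
For $L>0$ the set $X_L^m$ contains $\dot U_m$. Let $\F$ be a field, and let $e$ generate $\Ho^2(BS^1;\F)$. Let $\tau\in\Ho^{2nm}_{S^1}(X^m_L,\dot U_m;\F)$ be the pullback of the Thom class of $(U_m,\dot U_m)$ by the orthogonal projection $\pr$ onto $U_m$. We set
\[
s_k^m(W;\F)=\inf\{L>0\mid \tau e^{k-1}\ne0\text{ in }\Ho^*_{S^1}(X_L^m,\dot U_m;\F)\}.
\]
There is also a finite-dimensional version. Let $V=V_{m,M}$ be the span of the frequencies $-m<k\le M$, and put
\[
Y_L=\Big\{x\in S(V)\ \Big|\ \A(x)<L\int H_W(x)\,dt\Big\}.
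\]
Using the pairs $(Y_L,S(U_m))$ in the same formula, we obtain numbers $r_k^{m,M}(W;\F)$.

\medskip\noindent\textbf{Gutt--Hutchings capacities}

By \cite[Remark 4.8]{GH18}, $c_k^{GH}(W;\F)$ is the infimum of the $L$ for which the map
\[
\SH^{S^1,+,<L}_{n-1+2k}(W;\F)\to\SH^{S^1,+}_{n-1+2k}(W;\F)
\]
is non-zero. The original capacities are $c_k^{GH}(W)=c_k^{GH}(W;\Q)$.

\begin{thmA}
For every star-shaped domain $W$, every field $\F$ and every $k\ge1$,
\[
c_k^{GH}(W;\F)=\lim_{m\to\infty}s_k^m(W;\F)=\lim_{m,M\to\infty}r_k^{m,M}(W;\F).
\]
The sequence $s_k^m$ is non-increasing in $m$. It is eventually constant if $W$ is nice. It is constant and equal to $s_k(W;\F)$ if $W$ is convex.
\end{thmA}

\noindent\textbf{Ekeland--Hofer capacities}

We recall the definition from \cite{EH90}. Let $\Gamma$ be the group of equivariant homeomorphisms of $E$ of the form
\[
h(x)=e^{\gamma^+(x)}x^++x^0+e^{\gamma^-(x)}x^-+\kappa(x).
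\]
Here $\gamma^\pm$ are continuous, invariant and bounded on bounded sets, and $\kappa$ is continuous, equivariant and maps bounded sets to precompact sets. All three vanish on $\{\A\le0\}$ and outside some ball.

Let $\fr$ be the rational Fadell--Rabinowitz index \cite{FR78}, that is, the least $j\ge0$ such that $e^j=0$ in equivariant Alexander--Spanier cohomology. For an invariant set $\xi\subset E$ and a Hamiltonian $H$, put
\begin{gather*}
\Phi_H(x)=\A(x)-\int H(x)\,dt,\qquad \eh(\xi)=\inf_{h\in\Gamma}\fr\big(\xi\cap h(S(E^+))\big),\\
c_k(H)=\inf\{\sup\nolimits_\xi\Phi_H\mid\eh(\xi)\ge k\}.
\end{gather*}
Then $c_k^{EH}(W)$ is the infimum of $c_k(H)$ over the set $\mathcal F(W)$ of smooth $H\ge0$ that vanish near $W$ and equal $a|x|^2$ at infinity, where $a>\pi$ and $a\notin\pi\Z$. Gutt and Hutchings conjectured that $c_k^{EH}=c_k^{GH}$ on star-shaped domains \cite[Conjecture 1.9]{GH18}. We determine the values of $k$ for which this holds.

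\begin{thmBa}
Let $W\subset\R^{2n}$ be a star-shaped domain. Then
\[
c_k^{EH}(W)=c_k^{GH}(W)\qquad\text{for all }k\ge2.
\]
Moreover, $c_1^{EH}(W)\le c_1^{GH}(W;\F)$ for every field $\F$.
\end{thmBa}

\begin{thmBb}
There is a nice toric star-shaped domain $W\subset\R^6$ with
\[
c_1^{EH}(W)\le c_1^{GH}(W;\Z_2)\le20<21\le c_1^{GH}(W).
\]
\end{thmBb}

\begin{remark*}
The preprint \cite{GR24} of Gutt and Ramos compares the Floer complex with a Morse complex of $\Phi_H$ and states the equality of capacities for all $k$. According to \cite[Section 1.2.2]{LZ26}, these authors have since found a dynamically convex counterexample for $k=1$. In the same section, Li and Zhang announce a forthcoming proof that their sheaf-theoretic capacities equal $c_k^{EH}$ for $k\ge2$ and can differ from it for $k=1$. The identification of their capacities with $c_k^{GH}$ is conditional on \cite[Conjecture 1.23]{LZ26}. The distinction between $k=1$ and $k\geq2$ was thus anticipated by these authors. Our proofs use neither \cite{GR24} nor the announced results.
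\end{remark*}

These theorems rest on the following description of the homology itself.

\begin{thmC}
Let $W$ be a star-shaped domain and let $L>0$. With coefficients in any abelian group, there are isomorphisms
\[
\varinjlim_m\Ho_{*+2nm}(X_L^m,\dot U_m)\cong\SH^{+,<L}_{*+n+1}(W),\qquad
\varinjlim_m\Ho^{S^1}_{*+2nm}(X_L^m,\dot U_m)\cong\SH^{S^1,+,<L}_{*+n+1}(W),
\]
where the limits are taken along suspension maps. They are natural in $L$ and under inclusions of domains. Moreover:
\begin{enumerate}
\item If $W$ is nice and $L\nabla^2H_W>-2\pi m$, the $m$-th term already equals the limit.
\item If $W=C$ is convex, every term equals the limit, and the equivariant map $y\mapsto y^+$ is a weak homotopy equivalence $\{\Psi_C<L\}\to X_L^0$.
\end{enumerate}
\end{thmC}

For smooth, strongly convex, non-degenerate $C$ and $L\notin\sigma(\partial C)$, the isomorphism with the homology of $\{\Psi_C<L\}$ is due to Matijevi\'c \cite{Mat24} over $\Z_2$, building on Abbondandolo and Kang \cite{AK22}. Deutsch \cite{Deu26} extended it to all commutative coefficient rings under the same hypotheses.

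\medskip\noindent\textbf{Idea of the proofs.}
\begin{itemize}
\item Theorems C and A. Maximizing over $F_m$ is one half of the saddle point reduction of Amann and Zehnder \cite{AZ80}; see also Viterbo's equivariant Morse theory \cite{Vit89}. We count Floer half-cylinders whose boundary lies, modulo $F_m$, on a singular simplex. The use of half-cylinders and the triangularity argument come from \cite{AS06,AK22,Mat24}. Working with singular chains makes naturality easy and lets us deduce the equivariant case from the ordinary one.
\item Theorem B.1. The inequality $c_k^{EH}\le c_k^{GH}$ is a linking argument. For the converse we view $\tau e^{k-1}$ as the Euler class of $U_m\oplus\C^{k-1}$. Raising the coordinates of $\C^{k-1}$ to high powers kills all torsion obstructions to a nowhere vanishing section. This is where $k\ge2$ is used. High Fourier modes then turn the section into an element of $\Gamma$.
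\item Theorem B.2. For toric domains the question reduces to a mapping degree, and we arrange for this degree to be $2$.
\end{itemize}

\noindent\textbf{Outlook.} The proofs use homogeneity, and we do not treat Liouville subdomains of $\R^{2n}$ that are not star-shaped. It would also be interesting to describe $c_1^{EH}$ through the equivariant stable cohomotopy of $(X_L^m,\dot U_m)$.

\section{Floer complex of a Hamiltonian}\label{s:floer}

The letter $G$ always denotes a continuous, positively $2$-homogeneous function that is positive away from $0$. Strict inequalities between such functions are meant away from $0$. We call $G$ \emph{regular} if it is smooth away from $0$ and $Dx=\nabla G(x)$ has no non-zero $1$-periodic solution. So $LH_W$ is regular exactly when $W$ is nice and $L\notin\sigma(\partial W)$.

A smooth $H:\C^n\to\R$ is \emph{admissible} if, for some regular $G$, the difference $H-G$ is constant outside a compact set. In this case $\Phi_H$ satisfies the Palais--Smale condition, and there are $c,C>0$ with
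\begin{equation}\label{e:nonres}
\|Dx-\nabla H(x)\|_{L^2}\ge c\|x\|_{L^2}-C.
\end{equation}
Indeed, an unbounded sequence violating either property would, after normalization, subconverge to a non-zero periodic orbit of $G$. Both properties persist under compactly supported perturbations.

We use family Floer homology \cite{BO17,GH18}. Let $f(z)=\sum j|z_j|^2$ on $S^{2N+1}$. Its critical circles pass through the basis vectors $b_0,\dots,b_N$. Let $K_z(t,x)$ be a generic $S^1$-invariant family such that $K-H$ is compactly supported and $C^2$-small. The generators are the pairs $\gamma=(y,b_j)$, where $y$ is a $1$-periodic orbit of $K_{b_j}$. Their degree is $|\gamma|=\mu_{CZ}(y)+2j$, and a $C^2$-small minimum has $\mu_{CZ}=n$. The differential counts solutions of
\begin{equation}\label{e:floer}
\partial_su=Du-\nabla K_{z(s)}(t,u),\qquad \dot z=\nabla f(z),
\end{equation}
modulo $\R\times S^1$, with input at $s=+\infty$.

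Along solutions, the action is monotone up to an error that tends to zero with $K-H$. So if $a$ is not a critical value of $\Phi_H$, the generators of action less than $a$ span a subcomplex. We denote the homology of the quotient by $\HF^{N,>a}(H)$. The case $N=0$ is ordinary Floer homology, and the limit $N\to\infty$ is equivariant Floer homology.

We use the standard foundations of this theory. These are transversality for generic $K$ \cite{FHS95}, breaking and gluing at non-degenerate orbits, continuation maps, and coherent orientations, any two choices of which give isomorphic complexes \cite{FH93}. The homology is the same for all uniformly bounded compatible almost complex structures \cite[Section 3]{AK22}, which is why we may use $i$.

\medskip\noindent\textbf{Adapted Hamiltonians}

Let $G$ be regular. Take a smooth convex function $\varphi$ that vanishes on $[0,r]$, is strictly increasing afterwards, and has slope $1$ near infinity. Choose $r'>r$ with $\|\nabla^2(\varphi\circ G)\|<1$ on $\{G\le r'\}$. Let $\chi$ be a cutoff function equal to $1$ near $[0,r]$ and supported in $[0,r')$. For small $\delta>0$ we call
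\[
H=\varphi(G)+\delta\chi(G)|x|^2
\]
\emph{adapted} to $G$. On the invariant set $\{G\le r'\}$, the Hessian of $H$ has norm less than $2\pi$ and $H$ increases strictly along rays. So $0$ is the only $1$-periodic orbit there. Every other orbit has action $G\varphi'(G)-\varphi(G)>0$. Two further properties follow from the formula.
\begin{enumerate}
\item[(a)] If $\nabla^2G>-2\pi m$, then $\nabla^2H>-2\pi m$ uniformly, provided $\delta$ is small. This includes $m=0$.
\item[(b)] Finitely many Hamiltonians adapted to functions $G_i\ge G$ have a common lower bound adapted to $G$. To obtain one, take $r$ large and $\delta$ small.
\end{enumerate}

We use the usual description of the filtered groups by slopes; see \cite{Vit99}, \cite[Sections 5--7]{GH18} and \cite[Section 10]{Mat24}. If $G=LH_W$ is regular, $H$ is adapted to $G$, and $\varepsilon>0$ lies below the positive critical values of $\Phi_H$, then
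\begin{equation}\label{e:SH}
\SH^{+,<L}(W)=\HF^{0,>\varepsilon}(H),\qquad \SH^{S^1,+,<L}(W)=\varinjlim_N\HF^{N,>\varepsilon}(H).
\end{equation}
The maps induced by increasing $L$ or shrinking $W$ are the continuation maps.

For arbitrary $W$ and $L$, the filtered groups are defined as the direct limits of \eqref{e:SH} over the directed set of regular $G<LH_W$. For nice $W$ the functions $L'H_W$ with $L'<L$ are cofinal, so this agrees with the usual definition.

\section{The reduced action functional}

Let $H$ be continuous, possibly time-dependent, and equal to some $G$ plus a constant outside a compact set. Put
\[
\Phi_H^m(v)=\sup_{w\in F_m}\Phi_H(v+w)\quad(v\in E_m),\qquad X^m(G)=\{\Phi^m_G<0\}.
\]
We have $\Phi_H(v+w)\le\A(v)-c\|w\|^2+C$, and $\Phi_H$ is uniformly continuous on bounded sets. Hence $\Phi^m_H$ is finite and continuous, and
\begin{equation}\label{e:union}
X_L^m=X^m(LH_W)=\bigcup_{G<LH_W}X^m(G).
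\end{equation}
Let $P_m:E\to E_m$ be the orthogonal projection.

\begin{lemma}\label{l:tails}
Let $G<G'$. There is $m_0$ such that the following holds for all $m,M\ge m_0$.
\begin{enumerate}
\item If $x$ has frequencies $\le M$ and $y$ has frequencies $>M$, then $\Phi_G(x+y)\ge\Phi_{G'}(x)+\frac14\|y\|^2$.
\item $\Phi^m_{G'}\le\Phi_G$ on $E_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness and homogeneity, $G(a+b)\le G'(a)+C|b|^2$ for some $C$. Choose $m_0$ with $\pi m_0\ge2C$. Then (1) follows from $\frac12\|y\|^2=\A(y)\ge2C\|y\|_{L^2}^2$. For (2), combine $G(v)\le G'(v+w)+C|w|^2$ with $\A(w)\le-C\|w\|^2_{L^2}$ for $w\in F_m$.
\end{proof}

We say that $m$ is \emph{large for} $K$ if $\nabla^2K>-2\pi m$ uniformly.

\begin{lemma}\label{l:morse}
Let $K$ be a smooth compactly supported perturbation of an admissible Hamiltonian, and let $m$ be large for $K$. Then $\Phi_K^m$ is smooth and satisfies the Palais--Smale condition. Its critical points are the projections $P_my$ of the $1$-periodic orbits, with values $\Phi_K(y)$. If $y$ is non-degenerate, then so is $P_my$, and its Morse index is $\mu_{CZ}(y)-n+2nm$.
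\end{lemma}

\begin{proof}
The functional $\Phi_K$ is smooth and uniformly concave along $F_m$. So the maximizer $w(v)$ is unique and smooth, and $\nabla\Phi_K^m(v)=\nabla\Phi_K(v+w(v))$. This gives everything except the index.

Join $\nabla^2K(t,y(t))$ linearly to the identity matrix. Along this path $S$, the reduced Hessians have the same kernels and crossing forms as the operators $D-S$. By the spectral flow formula \cite{RS95}, the Morse index and $\mu_{CZ}$ change by the same amount. At the identity they equal $2nm$ and $n$.
\end{proof}

\noindent\textbf{Suspension maps}

Write $E_{m+1}=E_m\oplus\C^n$, and let $Y^m=\{\Phi^m_H<a\}$ with $H$ autonomous. Then $Y^m\times\C^n\subset Y^{m+1}$. If $c$ is a singular chain in $E_m$ and $B\subset\C^n$ is a large ball, then $c\times\partial B$ also lies in $Y^{m+1}$. Thus $c\mapsto c\times B$ defines a map
\[
\Sigma:\Ho_*(E_m,Y^m)\to\Ho_{*+2n}(E_{m+1},Y^{m+1}).
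\]
In equivariant homology, $c\times B$ stands for the associated disc bundle over $c$.

The same formula acts on the triad homology $\Ho_*(E_m;Y^m,U_m)$, which is the homology of $C_*(E_m)/(C_*(Y^m)+C_*(U_m))$. Since $E_m$ deformation retracts equivariantly onto $U_m$, one boundary map gives
\begin{equation}\label{e:triad}
\Ho_{*+1}(E_m;X^m(G),U_m)\cong\Ho_*(X^m(G),\dot U_m).
\end{equation}
This defines the suspension maps in Theorem C. The other boundary map, with values in $\Ho_*(U_m,\dot U_m)$, corresponds to $-\pr_*$. Hence $\pr_*$ intertwines $\Sigma$ with the Thom isomorphism.

\section{Half-cylinder moduli spaces}

Let $H$, $K$ and $N$ be as in Section \ref{s:floer}, and let $m\ge0$. For an $S^1$-space $Y$, put $Y_N=Y\times_{S^1}S^{2N+1}$. The points that flow backwards to $b_j$ under $\nabla f$ form the cell
\[
Q_j=\{z\in S^{2N+1}\mid z_0=\dots=z_{j-1}=0,\ z_j>0\}.
\]
It embeds in $\C P^N$ with codimension $2j$. For a generator $\gamma=(y,b_j)$, let $\M(\gamma)$ be the space of solutions of \eqref{e:floer} on $Z=(-\infty,0]\times\T$ with $z(0)\in Q_j$ and $u-y\in H^1(Z)$. We impose no boundary condition, and define
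\[
\ev_\gamma:\M(\gamma)\to(E_m)_N,\qquad \ev_\gamma(u,z)=[P_mu(0,\cdot),z(0)].
\]

\begin{lemma}\label{l:fred}
The space $\M(\gamma)$ is a Hilbert manifold that submerses onto $Q_j$, and $\ev_\gamma$ is Fredholm of index $-(|\gamma|-n+2nm)$. Suppose that $N=0$ and that $m$ is large for $K$. Then at the constant solution, $d\ev_\gamma$ is an isomorphism onto a complement of the negative eigenspace of $d^2\Phi_K^m(P_my)$.
\end{lemma}

\begin{proof}
The equation defines a smooth map into $L^2(Z)$. Indeed, $z(s)$ converges exponentially, the derivatives of $K$ of order at least two are bounded, and $H^1\subset L^p$ for $2\le p<\infty$. For fixed $z$, the linearization of the equation together with the evaluation is
\begin{equation}\label{e:lin}
\xi\mapsto(\partial_s\xi-D\xi+S\xi,\ P_m\xi(0)),\qquad S=\nabla^2K_{z(s)}(t,u).
\end{equation}
Replacing $S$ by its limit $S_y$ at $-\infty$ is a compact perturbation.

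For $S=S_y$, the first component is onto. Evaluation at $s=0$ identifies its kernel with the positive spectral subspace $\mathcal P\subset E$ of $D-S_y$. This is a maximal positive subspace for the non-degenerate form $d^2\Phi_{K_{b_j}}(y)$. If $m$ is large, the sum of $F_m$ and the negative eigenspace of the reduced Hessian is a maximal negative subspace, so it is complementary to $\mathcal P$. This proves the last assertion.

By Lemma \ref{l:morse}, the operator \eqref{e:lin} therefore has index $-(\mu_{CZ}(y)-n+2nm)$ for large $m$. Changing $m$ by one changes the target by $\C^n$, so the formula holds for all $m$. The codimension of $Q_j$ contributes $-2j$.

Finally, the first component of \eqref{e:lin} is onto for every $S$. An element of its cokernel solves the adjoint equation and vanishes on $\partial Z$, so it is zero by unique continuation.
\end{proof}

\begin{lemma}\label{l:compact}
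Every $(u,z)\in\M(\gamma)$ satisfies
\begin{equation}\label{e:action}
\Phi_{K_{b_j}}(y)+\int_Z|\partial_su|^2\le\Phi^m_{K_{z(0)}}(P_mu(0))+\eta,
\end{equation}
where $\eta$ tends to zero with $K-H$, and $\eta=0$ if $N=0$. The preimage under $\ev_\gamma$ of a compact set is compact up to breaking at $-\infty$.
\end{lemma}

\begin{proof}
The inequality follows from the energy identity and $\Phi(x)\le\Phi^m(P_mx)$. So the energy is bounded on the preimage of a compact set. By \eqref{e:nonres}, every unit interval then contains a point $s$ at which $\|u(s)\|_{L^2}$ is bounded. The energy bound extends this estimate to all $s$. The equation now gives local $H^1$ bounds, and interior elliptic estimates give $C^\infty_{\rm loc}$ compactness on $\{s<0\}$.

Near the boundary we use the following identity for $\xi\in H^1(Z)$, obtained by integrating by parts:
\[
\|\nabla\xi\|^2_{L^2}=\|\partial_s\xi-D\xi\|_{L^2}^2+\|\xi(0)^+\|^2-\|\xi(0)^-\|^2.
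\]
Apply it to $\chi(s)(u_\nu-u_{\nu'})$, where $\chi$ is a cutoff function equal to $1$ near $s=0$. Along a subsequence, $u_\nu$ converges in $L^2_{\rm loc}$ and $u_\nu(0)^+$ converges in $E$. Since $\nabla K$ is Lipschitz, $u_\nu$ converges in $H^1$ up to the boundary. Thus compactness can fail only at the cylindrical end.
\end{proof}

\begin{proposition}\label{p:theta}
Let $H$ be admissible, and let $a$ not be a critical value of $\Phi_H$. For all $m,N\ge0$ and any coefficients, there are homomorphisms
\[
\Theta:\Ho_{*+2nm}\big((E_m)_N,\{\Phi_H^m<a\}_N\big)\to\HF^{N,>a}_{*+n}(H).
\]
They are compatible with increasing $N$, with $\Sigma$, and with the inclusion and continuation maps for $H\le H'$. If $m$ is large for $H$, then $\Theta$ is an isomorphism.
\end{proposition}

\begin{proof}
\textbf{Definition.} By Smale's transversality theorem for Fredholm maps \cite{Sma65}, we may compute singular homology with smooth simplices all of whose faces are transverse to the finitely many maps $\ev_\gamma$. For such a simplex $c$, the fibre product $\M(c,\gamma)$ of $c$ and $\ev_\gamma$ has dimension $\dim c-2nm+n-|\gamma|$.

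The operators \eqref{e:lin} with a given limit $S_y$ form a convex set. Orient their determinant line once for each generator, and transport the orientation by the circle action. Linear gluing then induces coherent orientations of the Floer cylinders, and we use these in the Floer complex. Together with the complex orientations of the cells, they orient all $\M(c,\gamma)$ compatibly with gluing. The determinant lines for different $m$ differ by complex vector spaces, so one choice serves for all $m$. Put
\[
\Theta(c)=\sum_{\dim\M(c,\gamma)=0}\#\M(c,\gamma)\,\gamma.
\]

By Lemma \ref{l:compact}, these counts are finite. A one-dimensional space $\M(c,\gamma)$ has boundary $\M(\partial c,\gamma)$. By gluing at the cylindrical end, its ends correspond to pairs consisting of a point of some $\M(c,\gamma')$ and a rigid Floer trajectory from $\gamma'$ to $\gamma$. Hence $\Theta$ is a chain map. By \eqref{e:action}, it sends chains in $\{\Phi^m_H<a\}_N$ to generators of action less than $a$, since no generator has action close to $a$.

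\smallskip\noindent\textbf{Naturality.} A flow line with $z(0)\in S^{2N-1}$ stays in $S^{2N-1}$. This gives compatibility in $N$.

On the finite set $\M(c,\gamma)$, the coefficient of frequency $-m$ of $u(0)$ is bounded. Thus $\M(c\times B,\gamma)=\M(c,\gamma)$ for large $B$, and $\Theta\Sigma=\Theta$.

For $H\le H'$, let $K^s$ be a homotopy from $K'$ (for $s\le-1$) to $K$ (for $s\ge0$) that is monotone up to a small error. Consider the half-cylinder problem for $K^{s+R}$ with parameter $R\ge-1$. The proof of Lemma \ref{l:compact} applies, because $K^s\ge H-\eta$ and \eqref{e:nonres} holds outside an $s$-interval of length one. At $R=-1$ we obtain the map $\Theta$ for $K'$. As $R\to\infty$ we obtain the map $\Theta$ for $K$ followed by continuation. The rigid parametrized solutions give a chain homotopy between the two. The case $H=H'$ shows that $\Theta$ does not depend on $K$.

\smallskip\noindent\textbf{Isomorphism for $N=0$.} Since there are no critical values near $a$, we may replace the sublevel set of $\Phi^m_H$ by that of $\Phi_K^m$. By \eqref{e:action}, $\Theta$ respects the filtrations by $\Phi_K^m$ and by the action.

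By Lemma \ref{l:morse}, the relative homology across a critical level is freely generated by small negative discs $c_y$ centred at the critical points $P_my$ on that level. Let $y'$ be an orbit on the same level. Then \eqref{e:action} forces every element of $\M(c_y,y')$ to be constant and to evaluate at the centre of $c_y$. So this space is empty if $y'\neq y$. If $y'=y$ it is a single point, which is transverse by Lemma \ref{l:fred}. Thus $\Theta(c_y)=\pm y$ modulo generators of lower action. There are finitely many critical levels, and the five lemma applies.

\smallskip\noindent\textbf{Isomorphism for $N>0$.} Filter the singular complex by the subspaces $(E_m)_j$, and filter the Floer complex by the index $j$ of $b_j$. The map $\Theta$ respects these filtrations. The $j$-th quotient on the singular side has the homology of the product of the fibre pair with $(D^{2j},\partial D^{2j})$. Now $Q_j\cap S^{2j+1}=\{b_j\}$, and the intersection is transverse in $\C P^N$. So the induced map on the $j$-th quotients is the map for $N=0$ and the Hamiltonian $K_{b_j}$. The five lemma applies again.

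We have obtained a quasi-isomorphism of complexes of free abelian groups, so the result holds for all coefficients.
\end{proof}

\section{Positive ($S^1$-equivariant) symplectic homology and Clarke's duality}

In this section, homology means either ordinary or equivariant homology. An equivariant map that induces an isomorphism in ordinary homology also does so in equivariant homology.

\begin{lemma}\label{l:cone}
Let $H$ be adapted to $G$, and let $C>\sup|H-G|$. Put $X'=\{\Phi^m_G<-C\}$ and $Y=\{\Phi_H^m<\varepsilon\}$. Consider the maps induced by inclusion,
\[
\Ho_*(E_m;X^m(G),U_m)\longleftarrow\Ho_*(E_m;X',U_m)\longrightarrow\Ho_*(E_m,Y).
\]
The first is an isomorphism. The second is an isomorphism if $m$ is large for $H$.
\end{lemma}

\begin{proof}
The first claim follows from homogeneity. For the second, consider the inclusions
\[
\{\Phi_G^m<-3C\}\subset\{\Phi_H^m<-2C\}\subset X'\subset\{\Phi^m_H<0\}.
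\]
The composite of the first two is a homology isomorphism by homogeneity. The composite of the last two is one because $\Phi_H^m$ has no negative critical values. So all three inclusions are homology isomorphisms.

The only critical point in $Y$ is $0$. It is non-degenerate with negative eigenspace $U_m$, and $\Phi_H^m<0$ on $\dot U_m$. By the Morse lemma, $(U_m,U_m\cap X')\to(Y,X')$ is therefore a homology isomorphism. Equivalently, the complex $C_*(Y)/(C_*(X')+C_*(U_m))$ is acyclic. This complex is the kernel of the surjective chain map that induces the second arrow.
\end{proof}

\begin{lemma}\label{l:clarke}
Let $G$ be convex and $C^1$. On the $H^1$ loops with mean zero, put $\Xi(y)=\int G^*(Dy)\,dt-\A(y)$. Then $y\mapsto y^+$ is a homotopy equivalence $\{\Xi<0\}\to X^0(G)$.
\end{lemma}

\begin{proof}
Let $x=v+w$ with $v\in E^+$ and $w\in F_0$. The Fenchel--Young inequality gives
\[
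\Phi_G(x)\le\A(x-y)+\Xi(y)\le\A(v-y^+)+\Xi(y)=:I(v,y).
\]
The supremum over $w$ is attained, by coercivity and weak upper semicontinuity. At a maximizer, $\nabla G(x)$ has mean zero and negative part $Dx^-$. The solution of $Dy=\nabla G(x)$ then gives equality in both places. Hence $\Phi^0_G(v)=\min_yI(v,y)$. Also, $\Xi(y)=\min_vI(v,y)$.

The function $I$ is convex in $v$. It is convex in $y$ as well, because $\A(v-y^+)-\A(y)$ is the sum of an affine function and $-\A(y^-)$. So the open set $\{I<0\}$ projects onto $X^0(G)$ and onto $\{\Xi<0\}$ with convex fibres. By a partition of unity, both projections are homotopy equivalences. The map $y\mapsto(y^+,y)$ is a section of the second projection, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $G$ be regular. Combining \eqref{e:triad}, Lemma \ref{l:cone} and Proposition \ref{p:theta}, we obtain a map from $\Ho_{*+2nm}(X^m(G),\dot U_m)$ to the group \eqref{e:SH} in degree $*+n+1$. This map commutes with $\Sigma$. By property (b) of adapted Hamiltonians, it is independent of $H$ and natural in $G$. By property (a), it is an isomorphism if $\nabla^2G>-2\pi m$.

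Now take the direct limit over $m$ and over regular $G<LH_W$, using \eqref{e:union}. This gives the isomorphisms and their naturality.

For (1), use the cofinal family $L'H_W$. For (2), use the cofinal family of regular $G$ with $\nabla^2G>0$. The corresponding open sets $\{\Xi<0\}$ exhaust the cone $\R_{>0}\{\Psi_C<L\}$, since $(LH_C)^*=H_C^*/L$. Lemma \ref{l:clarke} then gives the weak equivalence.
\end{proof}

\section{Gutt--Hutchings capacities and spectral invariants}

\begin{proof}[Proof of Theorem A]
The projection $\pr$ and the Thom isomorphism give maps
\[
\Ho^{S^1}_{*+2nm}(X^m_L,\dot U_m;\F)\to\Ho_*(BS^1;\F)
\]
that are compatible with $\Sigma$. By duality over $\F$, such a map is non-zero for $*=2k-2$ exactly when $\tau e^{k-1}\ne0$. Hence $s_k^m$ is non-increasing in $m$.

The union of the sets $X_L^m$ over all $L$ is the contractible set $E_m\setminus\{0\}$. So these maps become isomorphisms as $L\to\infty$. By Theorem C, their limit over $m$ is therefore the map $\SH^{S^1,+,<L}\to\SH^{S^1,+}$. This proves $c_k^{GH}=\lim_m s_k^m$. The statements for nice and for convex domains follow from (1) and (2) of Theorem C.

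Finally, let $L<L'$ and let $m,M$ be large. By Lemma \ref{l:tails}(2), $Y_L\subset X^m_{L'}$. By Lemma \ref{l:tails}(1), projection to $V$ followed by normalization maps $X_L^m$ to $Y_{L'}$. Both maps are equivariant and respect $\tau$. Hence $r_k^{m,M}$ has the same limit as $s_k^m$.
\end{proof}

\section{Gutt--Hutchings capacities and Ekeland--Hofer capacities}

From now on $m\ge1$, $U=U_m$ and $V=V_{m,M}=U\oplus V^+$.

\begin{proposition}\label{p:upper}
We have $c_k^{EH}(W)\le c_k^{GH}(W)$ for all $k$, and $c_1^{EH}(W)\le c_1^{GH}(W;\F)$ for every field $\F$.
\end{proposition}

\begin{proof}
Let $c_k^{GH}(W;\F)<L'<L$ and $G=LH_W$. Take $m,M$ large, and let $Y$ be the closure of $Y_{L'}$. By Theorem A, $\tau e^{k-1}\ne0$ on $(Y,S(U))$. By Lemma \ref{l:tails}(2), $\Phi_G\le0$ on the closed set
\[
\xi=\R_{\ge0}Y+F_m.
\]
For every $\epsilon>0$ there is $H\in\mathcal F(W)$ with $H\ge G-L-\epsilon$, and then $\Phi_H\le L+\epsilon$ on $\xi$. So it suffices to show that for every $h\in\Gamma$, the set $Z=\xi\cap h^{-1}(S(E^+))$ has index at least $k$.

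Choose $R>1$ such that $h(x)=x$ for $\|x\|\ge R$. For $l>m$, let $B$ be the ball of radius $R$ in $U_l\ominus U$. On the pair
\[
(Y,S(U))\times(B,\partial B)\times([0,R],\{0,R\})
\]
define the equivariant map
\[
\phi(y,w,\rho)=\big(\pr_{U_l}h(x),\ \|h(x)^+\|-1\big)\in U_l\oplus\R,\qquad x=\rho y+w.
\]
On the subspace of the pair we have $\A(x)\le0$ or $\|x\|\ge R$. Hence $h(x)=x$ and $\phi\ne0$ there. Linear homotopies, which do not vanish on this subspace, deform $\phi$ first to the map for $h=\mathrm{id}$ and then to $(\pr y+w,\rho-1)$.

By the Thom isomorphism, the pullback by $\phi$ of the Thom class of $U_l\oplus\R$ therefore has non-zero product with $e^{k-1}$. This pullback is supported on $\phi^{-1}(0)$. So $e^{k-1}\ne0$ on every invariant neighbourhood of the set $Z_l=\{\rho y+w\mid\phi(y,w,\rho)=0\}\subset\xi$.

Let $x_l\in Z_l$. Then $\|x_l\|\le R$, and the $F_m$-component of $x_l$ is a projection of $-e^{-\gamma^-(x_l)}\kappa(x_l)$. The remaining component lies in the finite-dimensional space $V$. So $x_l$ subconverges to a point of $Z$. Thus every neighbourhood of $Z$ contains some $Z_l$.

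For $\F=\Q$, the continuity of the index \cite{FR78} gives $\fr(Z)\ge k$. For $k=1$ and any field we obtain $Z\ne\emptyset$, which means $\fr(Z)\ge1$.
\end{proof}

For the converse, fix $k\ge2$ and $L<L'<c_k^{GH}(W)$. Put $G=LH_W$ and $G'=L'H_W$. Fix $M$ as in Lemma \ref{l:tails}, and then take $m\ge2M(M+1)$ sufficiently large. Let $\C_j$ be the representation of $S^1$ of weight $j$.

\begin{lemma}\label{l:obstruction}
There are $j\ge1$, $\delta>0$ and smooth equivariant maps
\[
p:S(V)\to U,\qquad a:S(V)\to\C_j^{k-1}
\]
such that $p=\pr$ on $\{\A\le\delta\}$ and $(p,a)$ has no zero on $\{\Phi_{G'}\le0\}$.
\end{lemma}

\begin{proof}
Choose $L''\in(L',c_k^{GH}(W))$. By Lemma \ref{l:tails}(2), the compact set $S(V)\cap\{\Phi_{G'}\le0\}$ lies in $X^m_{L''}$ for large $m$. Let $X\subset S(V)\cap X^m_{L''}$ be a compact invariant neighbourhood of this set with smooth boundary.

For small $\delta$, the set $X_0=S(V)\cap\{\A\le2\delta\}$ has smooth boundary, lies in the interior of $X$, and deformation retracts equivariantly onto $S(U)$. The projection $\pr$ has no zero on $X_0$. By \cite{Ill83}, $(X,X_0)$ is a finite $S^1$-CW pair. Points outside $X_0$ have $x^+\neq0$, so their stabilizers have order at most $M$.

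We denote $\Z_q$-fixed sets by a superscript $q$. Let $\tau_q$ be the pullback of the Thom class of $U^q$. We claim that
\begin{equation}\label{e:vanish}
\tau_qe^{k-1}=0\quad\text{in }\Ho^*_{S^1}(X^q,X_0^q;\Q).
\end{equation}
A fixed loop has the form $x(t)=y(qt)$, with $\A(x)=q\A(y)$ and $\int H_W(x)=\int H_W(y)$. So $x\mapsto y$ maps $(X^q,S(U^q))$ into $(X^{m'}_{L''},\dot U_{m'})$, where $m'=\lceil m/q\rceil$. This map is equivariant with respect to the $q$-fold covering of $S^1$, which multiplies $e$ by $q$. By Theorem A, $s_k^{m'}(W;\Q)\ge c_k^{GH}(W)>L''$. This proves \eqref{e:vanish}.

Start with $j=M!$ and with the map $g=(\pr,0)$ on $X_0$. We will extend $g$ to an equivariant map $X\to(U\oplus\C_j^{k-1})\setminus\{0\}$. Along the way we allow composition with the maps
\[
\theta_d(w,a_1,\dots,a_{k-1})=(w,a_1^d,\dots,a_{k-1}^d).
\]
This replaces $j$ by $dj$ and leaves $g|_{X_0}$ unchanged.

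We argue by downward induction on $q\le M$. Suppose that $g$ is defined on $X_0\cup X^{q+1}\cup\dots\cup X^M$, and let $B$ be the intersection of this set with $X^q$. The relative cells of $(X^q,B)$ have the form $S^1/\Z_q\times D^i$. They must be mapped into
\[
(U^q\oplus\C_j^{k-1})\setminus\{0\}\simeq S^\nu,\qquad \nu=\dim U^q+2k-3.
\]
Note that $\nu$ is odd and $\nu\geq3$. Since $S^1$ is connected, the obstructions lie in the untwisted groups $\Ho^{i+1}(X^q/S^1,B/S^1;\pi_i(S^\nu))$.

The first obstruction, for $i=\nu$, is the relative Euler class. Rationally, it is the class in $\Ho^{\nu+1}_{S^1}(X^q,B;\Q)$ obtained by pulling back the Thom class of $U^q\oplus\C_j^{k-1}$ along any equivariant extension of $g|_B$, with zeros allowed. Such an extension is linearly homotopic to $(\pr,0)$ relative to $X_0^q$. So the class restricts to $\pm j^{k-1}\tau_qe^{k-1}=0$ on $(X^q,X_0^q)$.

The kernel of this restriction is a quotient of $\Ho^\nu(B/S^1,X_0^q/S^1;\Q)$. That group vanishes for dimension reasons. Indeed, $B\setminus X_0$ lies in the spaces $V^{q'}$ with $q'\ge2q$, and
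\[
\dim V^{q'}\le2n\Big(\frac m{2q}+1+M\Big)\le\frac{2nm}q\le\dim U^q<\nu.
\]
Hence the first obstruction is torsion. The map $\theta_d$ has degree $d^{k-1}$ on $S^\nu$. Since $k\ge2$, composition with a suitable $\theta_d$ kills this obstruction.

The mapping telescope of $\theta_2,\theta_3,\dots$ is the rationalization of $S^\nu$. As $\nu$ is odd, it is a $K(\Q,\nu)$. So for each $i>\nu$, some $\theta_d$ annihilates the finite group $\pi_i(S^\nu)$. This removes the finitely many higher obstructions one after another and completes the induction.

Finally, extend $g$ equivariantly to $S(V)$, allowing zeros outside $X$. Approximate it by a smooth equivariant map $(p,a)$ without changing it on $\{\A\le\delta\}$.
\end{proof}

\begin{lemma}\label{l:realize}
For every $R>0$ there is $h\in\Gamma$ with $\fr\big(h(S(E^+))\cap\{\Phi_G\le R\}\big)\le k-1$.
\end{lemma}

\begin{proof}
Extend $p$ and $a$ to $V$ by $1$-homogeneity, and put $d=p-\pr$. For $v\in V^+$ and $w\in U$, we have $d(v+w)=0$ unless $\A(v+w)\ge\delta\|v+w\|^2$. Therefore $\|d(v+w)\|\le C\|v\|$ for some $C$.

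Let $E'=E^+\ominus V^+$. We first construct linear isometric embeddings $\iota_v:U\to E'$ that depend smoothly and equivariantly on $v\in S(V^+)$. Let $v_\alpha$ and $w_\beta$ be orthonormal complex coordinates of frequencies $k_\alpha>0$ and $l_\beta\le0$. Choose positive integers $N_{\alpha\beta}$ such that the numbers $N_{\alpha\beta}k_\alpha+l_\beta$ are distinct and larger than $M$. For each pair $(\alpha,\beta)$, give $\iota_vw$ the coordinate
\[
v_\alpha^{N_{\alpha\beta}}w_\beta\Big(\sum_{\alpha'}|v_{\alpha'}|^{2N_{\alpha'\beta}}\Big)^{-1/2}
\]
along a fixed unit vector of that frequency. All images lie in one finite-dimensional space. We extend $\iota_v$ to $v\ne0$ by $0$-homogeneity.

Put $t_0=1/(2C+2)$. Let $\chi$ be a cutoff function with values in $[0,1]$ that vanishes near $0$ and equals $1$ on $[t_0,\infty)$. For $v+y\in S(E^+)$, with $v\in V^+$ and $y\in E'$, and for $\lambda\ge2$, define
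\[
w=\chi(\|v\|)\iota_v^*y,\qquad z=y+\iota_vd(v+w),\qquad g_\lambda(v+y)=v+w+\lambda z.
\]
If $\|v\|\le t_0$, then $\|z\|\ge1-(C+1)\|v\|\ge\frac12$. If $\|v\|\ge t_0$, then $\iota_v^*z=p(v+w)$, so $\|z\|\ge\|p(v+w)\|$. By Lemma \ref{l:tails}(1),
\[
\Phi_G(g_\lambda(v+y))\ge\Phi_{G'}(v+w)+\tfrac14\lambda^2\|z\|^2.
\]
The points $v+w$ lie in a compact subset of $V$, and $\Phi_{G'}>0$ at the non-zero common zeros of $p$ and $a$. Hence, for large $\lambda$, there is $\epsilon>0$ such that $\Phi_G(g_\lambda(v+y))\ge\epsilon$ whenever $a(v+w)=0$.

Choose $\rho\ge1$ with $\rho^2\epsilon>R$. Then projection to $V$ followed by $a$ maps $\rho g_\lambda(S(E^+))\cap\{\Phi_G\le R\}$ equivariantly into $\C_j^{k-1}\setminus\{0\}$. The latter space has index $k-1$.

It remains to extend $\rho g_\lambda$ to an element of $\Gamma$. Now let $v,w,y$ denote the components of a point $x\in E$ in $V^+$, $U$ and $E'$. On $S(E^+)$, the map $\rho g_\lambda$ is obtained by applying in turn the time-one maps of the vector fields
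\[
(\log\lambda)\,y,\qquad \lambda^{-1}\chi(\|v\|)\iota_v^*y,\qquad \lambda\,\iota_vd(v+w),\qquad(\log\rho)(v+w+y).
\]
These fields are equivariant and Lipschitz on bounded sets. Each is the sum of a multiple of $x^+$ and a map into a finite-dimensional space.

The trajectories starting on $S(E^+)$ stay in a bounded set on which $\A$ has a positive lower bound. In the first two steps $\A\ge\frac12$, because $\lambda\geq2$. In the third step, a point moves only if $\A(v+w)\ge\delta\|v\|^2$, and its $E'$-component has norm at least $\lambda/2$ if $\|v\|\le t_0$. The fourth step increases $\A$.

We may therefore multiply the fields by an invariant cutoff function that vanishes on $\{\A\le0\}$ and outside a ball, without changing these trajectories. By variation of constants, the resulting flows lie in $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem B.1]
By Proposition \ref{p:upper}, it remains to show that $c_k(H)\ge L$ for $k\ge2$, $H\in\mathcal F(W)$ and $L<c_k^{GH}(W)$. Both capacities are monotone and conformal, so we may assume that $W$ is nice and non-degenerate. We use the familiar device of deforming a Hamiltonian while keeping its low action spectrum fixed.

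Suppose that $H$ vanishes on $\{H_W\le1+4\epsilon\}$. Choose a smooth convex $\varphi$ that vanishes on $[0,1+\epsilon]$ and equals $Lr-\zeta$ for $r\ge1+2\epsilon$. Then $\zeta>L$. Let $\beta$ be a non-decreasing cutoff function that goes from $0$ to $1$ on $[1+3\epsilon,1+4\epsilon]$. Choose $b\notin\pi\Z$ with $b|x|^2-G\ge H$, and put
\[
B_t=\beta(H_W/t)\,(b|x|^2-G),\qquad H_t=\varphi(H_W)+B_t\qquad(t\ge1).
\]
Then $H_1\ge H$, so $c_k(H)\ge c_k(H_1)$. Suppose, for a contradiction, that $c_k(H_1)<L$.

The function $c(t)=c_k(H_t)$ is finite and continuous, since $|c(t)-c(t')|\le\sup|H_t-H_{t'}|$. It is positive, because $\Phi_{H_t}$ has a positive lower bound on a small sphere in $E^+$.

Moreover, $c(t)$ is a critical value of $\Phi_{H_t}$, by the deformation argument of \cite{EH90}. Indeed, suppose it is not, and let $\eta>0$ be small. Choose $h\in\Gamma$ such that $h(S(E^+))\cap\{\Phi_{H_t}\le c(t)-\eta\}$ has index less than $k$. Cut off the gradient flow outside a large ball and outside $\{|\Phi_{H_t}-c(t)|\le2\eta\}\subset\{\A>0\}$. This flow lies in $\Gamma$. By the Palais--Smale condition, it pushes the rest of the bounded set $h(S(E^+))$ above the level $c(t)+\eta$. This contradicts the definition of $c(t)$.

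The action of a periodic orbit of $H_t$ is the mean of $\frac12\langle x,\nabla H_t\rangle-H_t$. Since $\langle x,\nabla B_t\rangle\ge2B_t$, the orbits in the invariant region $\{H_W\ge1+2\epsilon\}$ have action at least $\zeta>L$. The actions of the other orbits form a finite set that does not depend on $t$. Hence $c(t)=c(1)<L$ for all $t$.

Now take $h$ from Lemma \ref{l:realize} with $R=L+1$. We have $H_t\le G+B_t$ and $B_t\le C|x|^4/t$, and $h(S(E^+))$ is bounded in $L^4$. So for large $t$ we have $\Phi_{H_t}\ge\Phi_G-1$ on $h(S(E^+))$. It follows that $\eh\{\Phi_{H_t}\le L\}\le k-1$. Thus $c(t)\ge L$, which is the desired contradiction.
\end{proof}

\section{The first capacity}

Let $n=3$ and $\mu(x)=\pi(|x_1|^2,|x_2|^2,|x_3|^2)$. We consider domains with $H_W=g\circ\mu$, where $g$ is smooth, positive and $1$-homogeneous on $\R^3_{\ge0}\setminus\{0\}$. Put $\Omega=\{g\le1\}$ and
\[
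\bar\Phi_L(x)=\A(x)-Lg\Big(\int\mu(x)\,dt\Big),\qquad \bar Y_L=S(V)\cap\{\bar\Phi_L<0\}.
\]
Averaged action functionals of this kind also appear in the study of Hamiltonian delay equations \cite{AFS20}.

\begin{lemma}\label{l:average}
Let $L\notin\sigma(\partial W)$ and let $m,M$ be large. Then an equivariant isotopy of $S(V)$ that fixes $S(U)$ takes $Y_L$ to $\bar Y_L$.
\end{lemma}

\begin{proof}
The $C^1$ functions $\Phi_s=(1-s)\Phi_{LH_W}+s\bar\Phi_L$ are negative on $S(U)$. So it suffices to show that $0$ is a regular value of $\Phi_s|_{S(V)}$ for every $s\in[0,1]$.

Suppose that this fails along a sequence $m,M\to\infty$. By homogeneity, we obtain critical points of $\Phi_s|_V$ of norm one. The gradient of $\Phi_s$ is $x^+-x^-$ plus a compact map. So these points subconverge to a non-zero critical point $x\in E$ of some $\Phi_s$.

This loop solves $\dot x_j=i\theta_j(t)x_j$ with real functions $\theta_j$. Hence $\mu(x)$ is constant, and $x$ is a $1$-periodic orbit of $LH_W$. This contradicts $L\notin\sigma(\partial W)$.
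\end{proof}

\begin{proof}[Proof of Theorem B.2]
Let $T_1$ be the polygonal path through the points
\[
o=(16,16,16),\qquad p_1=(16,9,9),\qquad(16,8,24),\qquad q_1=(16,24,96).
\]
Define $T_j$, $p_j$ and $q_j$ by cyclic permutation of the coordinates, so that the $j$-th coordinate equals $16$ on $T_j$. Put $T=T_1\cup T_2\cup T_3$ and $\Omega_0=[0,1]\,T$.

The ratio of the largest to the smallest coordinate increases strictly along each $T_j$. So two points of $T$ on one ray have the same path parameter. They are then cyclic permutations of each other, and hence equal. Thus each ray meets $T$ at most once. Note also that for any compact set disjoint from $\Omega_0$, there is a smooth $\Omega\supset\Omega_0$ that avoids it.

By Theorem A, Lemma \ref{l:average} and Proposition \ref{p:upper}, it suffices to find $\Omega\supset\Omega_0$ such that, for all $m,M\ge1$:
\begin{enumerate}
\item $\tau=0$ on $(\bar Y_{21},S(U))$ over $\Q$;
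\item $\tau\ne0$ on $(\bar Y_{20},S(U))$ over $\Z_2$.
\end{enumerate}
Let $\Delta_L=\{\eta\in\R^3_{\ge0}\mid\eta_1+\eta_2+\eta_3=L\}$. Inequalities between vectors are meant coordinatewise.

\smallskip\noindent\textbf{Claim} (1). Let $\Omega\supset\Omega_0$ be arbitrary. In $T\times\Delta_{21}$, consider the integral chain
\[
\sum_{j=1}^3\Big(\{q_j\}\times\{\eta_j\le16\}+T_j\times\{\eta_j=16\}\Big)-\{o\}\times\{\eta\le o\}.
\]
If the three bands $T_j\times\{\eta_j=16\}$ are suitably oriented, the boundary of this chain lies over $\partial\Delta_{21}$. Its degree over $\Delta_{21}$ is $3-1=2$. Every point $(\zeta,\eta)$ of the chain satisfies $\eta\le\zeta$.

Let $s_j$ range over the $L^2$-unit sphere of the $j$-th coordinate summand of $V^+$, and put
\[
x_j=\pi^{-1/2}\big(\sqrt{\zeta_j-\eta_j}+\sqrt{\eta_j}\,s_j\big).
\]
Then $\int\mu(x)=\zeta\in\Omega$ and $\A(x)\ge21$, so $\bar\Phi_{21}(x)\ge0$. Over $\partial\Delta_{21}$, one of the spheres collapses. After normalization, we therefore obtain an $S^1$-invariant oriented cycle in $S(V)\setminus\bar Y_{21}$. It has degree $\pm2$ under the retraction $S(V)\setminus S(U)\to S(V^+)$.

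In the closed oriented manifold $S(V)_N$, the class $\tau\in\Ho^*(S(V)_N,S(U)_N)$ is Poincar\'e dual to $S(V^+)_N$. So the Borel construction of our cycle is dual to $\pm2\tau$. Since the cycle avoids $\bar Y_{21}$, the class $2\tau$ vanishes on $((\bar Y_{21})_N,S(U)_N)$. Taking $N$ large proves the claim.

\smallskip\noindent\textbf{Claim} (2). Let $\Delta=\Delta_{20}$ and $Q=[0,100]^3$. Consider the compact semialgebraic set
\[
P=\{(\eta,b)\in\Delta\times Q\mid\eta+b\in\Omega_0\}.
\]
Radial projection of $\eta+b$ defines a continuous map $\zeta:P\to T$ with $\eta\le\zeta$.

Let $c$ be a $2$-chain modulo $2$ in $P$ whose boundary lies over $\partial\Delta$. We show that its degree $d\in\Z_2$ over $\Delta$ is zero. Cut $T$ at the points $p_j$. After triangulating, this gives a decomposition $c=c_0+c_1+c_2+c_3$, where $c_0$ lies over the central piece and $c_j$ lies over the outer piece of $T_j$.

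Over $p_j$ we have $\eta_j\ge20-9-9=2$. So $c_j$ has a well-defined degree $d_j$ over the connected set $\{\eta_j<2\}\cap\operatorname{int}\Delta$. On $c_0$ and on $c_j$ we have $\eta_j\le16$. Computing $d$ near each of the three vertices of $\Delta$ therefore gives
\[
d=d_2+d_3=d_1+d_3=d_1+d_2.
\]
Adding the three equations yields $3d=0$, so $d=0$.

Hence the restriction $\Ho^2(\Delta\times Q,\partial\Delta\times Q;\Z_2)\to\Ho^2(P,P\cap(\partial\Delta\times Q);\Z_2)$ vanishes. By Lefschetz duality, $(\Delta\times Q)\setminus P$ carries a $3$-chain $c'$ modulo $2$ whose boundary lies over $\partial Q$ and whose degree over $Q$ is one. Choose $\Omega\supset\Omega_0$ inside $[0,100)^3$ so that it avoids $\eta+b$ for all $(\eta,b)$ in the support of $c'$.

Now let $s_j$ range over the $L^2$-unit sphere of the $j$-th coordinate summand of $U$. For $(\eta,b)$ in $c'$, put
\[
x_j=\pi^{-1/2}\big(\sqrt{\eta_j}\,e^{2\pi it}+\sqrt{b_j}\,s_j\big).
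\]
Then $\A(x)\le20$ and $\int\mu(x)=\eta+b\notin\Omega$, so $\bar\Phi_{20}(x)<0$. Over the faces $b_j=0$, one of the spheres collapses. Over the faces $b_j=100$, we can shrink $\eta$ to zero while keeping $\bar\Phi_{20}<0$.

After normalization, this gives a relative cycle of $(\bar Y_{20},S(U))$ that $\pr$ maps to the generator of $\Ho_{6m}(U,\dot U;\Z_2)$. Thus the image of $\tau$ in ordinary cohomology is non-zero, and so $\tau\neq0$.
\end{proof}

\end{document}
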